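# A subexponential estimate of the number of mappings onto modular curves and other curves with real multiplication

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Y$ be a curve over $\overline{\mathbb Q}$ whose Jacobian has a factor of dimension at least two with real multiplication. We prove that a complex curve of genus $g$ has at most $e^{o(g)}$ nonconstant maps to $Y$. This applies to every modular curve of genus at least two. It also gives varieties $Y$ of general type, in every dimension, onto which a canonically polarized $n$-fold $X$ has at most $e^{o(K_X^n)}$ dominant rational maps. The proof combines the arithmetic Hodge index theorem with a new estimate for quadratic maps between spheres.

## 0. Introduction

For complex projective varieties $X$ and $Y$ we write $R(X,Y)$ for the set of dominant rational maps from $X$ to $Y$.

**Theorem 0.1** (de Franchis [Fra]). *If $Y$ is a curve of genus at least two, then $R(X,Y)$ is finite.*

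How large can this set be? Bandman and Dethloff [BD] gave an effective answer for manifolds with ample canonical bundles, with an exponent quadratic in $K_X^n$. For a curve $X$ of genus $g$, Kani's estimate [Kan] was improved to bounds of the shape $(cg)^{2g}$ in [Tan1], [NP] and [CF]. The estimate of [Cha] is slightly more than exponential, and [Tan2] is the most recent one for varying targets. For a fixed target, packing in the lattice $\operatorname{Hom}(J(X),J(Y))$ gives $C(Y)^g$. We have found no subexponential bound in the literature, for any $Y$. Much more is expected:

**Conjecture 0.2** (Heier [Hei]). *For curves of genus at least two, $\#R(X,Y)$ is bounded by a polynomial in the genus of $X$.*

We get below the exponential bound for a large class of targets. Say that an abelian variety $A$ has *property* (R) if the unit of $\operatorname{End}(A)\otimes\mathbb R$ is a sum of $\dim A$ nonzero orthogonal idempotents. Examples are elliptic curves, abelian varieties with multiplication by a totally real field of degree $\dim A$, and their products.

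**Theorem 0.3.** *Let $Y$ be a smooth projective curve over $\overline{\mathbb Q}$ whose Jacobian contains an abelian subvariety of dimension at least two with property* (R). *For every $\varepsilon>0$ there is a constant $C(Y,\varepsilon)$ such that every smooth complex projective curve $X$ of genus $g$ satisfies*
$$\#R(X,Y)\le C(Y,\varepsilon)\,e^{\varepsilon g}.$$

The hypothesis holds for all modular curves and Fermat curves of genus at least two (Corollary 5.1). Theorem 5.2 is a version in higher dimension. We do not prove Conjecture 0.2, and we do not treat arbitrary targets.

The idea is to specialize $X$ to a number field, where it becomes an arithmetic surface. The height of the image of a map $X\to A$ is a quartic form in the map, and the maps coming from $Y$ are nondegenerate near-zeros of this form. Property (R) and the Hodge index theorem express the form through quadratic maps between spheres. Section 1 shows that such maps have a small Schatten norm. Sections 2–4 show that this leaves no room for exponentially many near-zeros, and Section 5 finishes the proof.

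Several ideas come from elsewhere. Lemma 2.3 is a relative of Mumford's gap principle [Mum]. Perturbing archimedean metrics, as in Proposition 4.1, goes back to [SUZ], and the Hodge index theorem is used for uniform bounds in [LSW] and [Yua]. Conditioning on Gaussian observations is Eldan's stochastic localization ([Eld], [EM]). Section 1 borrows matrix product vectors [FNW] and an inequality for tensor products with the identity [AHW] from quantum information theory.

We use the following notation:

- $\|\cdot\|_p$: the Schatten $p$-norm, so that $\|\cdot\|_\infty$ is the operator norm;
- $\nabla^ju$: the $j$-th derivative of $u$, viewed as a linear map on the $j$-th tensor power;
- $\operatorname{Ent}(\mu)$, $\operatorname{KL}(\mu'|\mu)$: entropy and relative entropy;
- $c$, $C$: positive constants, which may change from line to line.

## 1. Quadratic maps between spheres

This section is independent of the others. Its result is

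**Theorem 1.1.** *For each $\eta>0$ the following holds for all large $n$. If $C_1,\dots,C_N$ are real symmetric $n\times n$ matrices with $\sum_j(v^tC_jv)^2=|v|^4$ for all $v\in\mathbb R^n$, then*
$$\sum_{i,j}(\operatorname{tr}C_iC_j)^2<\eta n^3.$$

The bound $n^3$ is easy, but we need the gain. The problem is close to that of superlinear lower bounds for sums-of-squares formulas, which [HWY] treats for integer coefficients.

Give the space of real $n\times n$ matrices the product $\langle a,b\rangle=\operatorname{tr}a^tb$. We call an operator on this space *cp* (completely positive) if it has the form $\Theta(a)=\sum_zT_zaT_z^t$. We recall three facts.

a) Sums, products and tensor products of cp operators are cp, and $\operatorname{Tr}\Theta=\sum(\operatorname{tr}T_z)^2\ge0$. Since $\Theta$ commutes with transposition, $\Theta=\Theta_S+\Theta_A$, where the summands act on symmetric and on skew matrices respectively.

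b) The operator $J_\Theta=\sum\langle T_z,\cdot\rangle T_z\ge0$ has the same matrix entries as $\Theta$, in a different order. So $\Theta\mapsto J_\Theta$ preserves the Hilbert–Schmidt product, and $n^2$ matrices $T_z$ always suffice. If $\Theta$ is self-adjoint, the $T_z^t$ define the same $\Theta$.

c) Put $h_0=1$ and
$$h_k=\max\langle uu^t,\Theta^{\otimes k}(vv^t)\rangle=\max\sum_{z_1,\dots,z_k}\big(u^t(T_{z_1}\otimes\dots\otimes T_{z_k})v\big)^2,$$
with maxima over unit vectors $u,v\in(\mathbb R^n)^{\otimes k}$. If $\Theta$ is positive semidefinite, the maximum is attained with $u=v$.

The proof compares an upper and a lower bound for $h_k$.

**Lemma 1.2.** *Let $\Theta$ be cp and positive semidefinite. Suppose that $\Theta\le\mathrm{id}+U$ and $\Theta_S\le\varepsilon\,\mathrm{id}+U$, where $U=\sum\langle E_l,\cdot\rangle E_l$ and $\sum\|E_l\|_\infty^2\le\varepsilon\le1$. Then $h_{2m}\le(8m\varepsilon)^m$.*

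*Proof.* Put $\Lambda=\Theta^{\otimes(k-1)}$ and $[a]^2=\langle a,\Lambda a\rangle$. This defines a seminorm. If $\Lambda(a)=\sum TaT^t$, then
$$[uv^t]^2=\sum(u^tTu)(v^tTv)\le h_{k-1}|u|^2|v|^2.$$
Hence $[a]^2\le h_{k-1}\|a\|_1^2$.

Let $w=\sum e_i\otimes w_i$ be a unit vector. At $ww^t$ the quadratic form of $\mathrm{id}\otimes\Lambda$ equals $\sum[w_iw_j^t]^2\le h_{k-1}$. That of $U\otimes\Lambda$ equals
$$\sum_l\Big[\sum_{i,j}E_l(i,j)w_iw_j^t\Big]^2\le\varepsilon h_{k-1}.$$
Thus $h_k\le2h_{k-1}$.

Moreover, $\Theta^{\otimes k}$ is at most $\Theta_A^{\otimes k}$ plus the $k$ operators obtained from $\Theta^{\otimes k}$ by replacing one factor with $\Theta_S$. For odd $k$, the operator $\Theta_A^{\otimes k}$ kills the symmetric matrix $ww^t$. So $h_k\le2k\varepsilon h_{k-1}$ for odd $k$. Multiplying these inequalities gives the lemma. ∎

**Lemma 1.3.** *Let $\Theta(a)=\sum T_zaT_z^t$. Let $\Psi(a)=\sum B_jaB_j^t$ be self-adjoint, with $\Psi(I)\le D$ and $J_\Psi\le D$. Put*
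$$\mathcal D(T)=\sum_{j,l}B_lB_jTB_lB_j,\qquad \sigma=\sum_z\|\mathcal D(T_z)\|_2^2.$$
*Then $h_{2m}\ge n^{-3}(\sigma/nD^4)^{2m}$.*

*Proof.* Let $Z$ be the coordinate space indexed by $j$. We may assume $\dim Z\le n^2$. Define $M_a:\mathbb R^n\to Z$ and $N_b:Z\to\mathbb R^n$ by
$$M_a(j,c)=B_j(c,a),\qquad N_b(d,l)=B_l(b,d).$$
Each of $\sum M_a^tM_a$, $\sum M_aM_a^t$, $\sum N_b^tN_b$, $\sum N_bN_b^t$ is either $\Psi(I)$ or the Gram matrix of the $B_j$. So each is at most $D$. Put
$$L_z=\sum_{a,b}T_z(a,b)\,M_a\otimes N_b,\qquad \mathcal L(W)=\sum_zL_zWL_z^t.$$

The vectors $s_e(c,l)=B_l(e,c)$ and $t_f(j,d)=B_j(d,f)$ satisfy $\langle t_f,L_zs_e\rangle=\mathcal D(T_z)(e,f)$. The matrices $W=\sum s_es_e^t$ and $W'=\sum t_ft_f^t$ have Hilbert–Schmidt norm at most $\sqrt nD$, and $\langle W',\mathcal LW\rangle=\sigma$. Hence $\|\mathcal LW\|_2/\|W\|_2\ge\sigma/nD^2$.

We have $0\le W\le\|W\|_2I$, and $\mathcal L$ and $\mathcal L^*$ preserve the order on matrices. Together with Jensen's inequality this gives
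$$(\sigma/nD^2)^{2m}\le\frac{\langle W,(\mathcal L^*\mathcal L)^mW\rangle}{\|W\|_2^2}\le\langle I,(\mathcal L^*\mathcal L)^mI\rangle=\sum_{z_1,\dots,z_{2m}}\|L_{z_{2m}}^t\cdots L_{z_2}^tL_{z_1}\|_2^2.$$

Each entry of the last product has the form $u^t(T_{z_1}\otimes\dots\otimes T_{z_{2m}})v$. Here $u(a_1,\dots,a_{2m})$ is a fixed entry of $M_{a_{2m}}^t\cdots M_{a_2}^tM_{a_1}$, and $v$ is formed in the same way from the $N_b$. Summing over the entries, we have $\sum|u|^2\le nD^{2m}$ and $\sum|v|^2\le n^2D^{2m}$. So the right side is at most $n^3D^{4m}h_{2m}$. ∎

*Proof of Theorem 1.1.* Suppose that the inequality fails for some $\eta\le1$ and arbitrarily large $n$.

*Step 1: the operator $\Phi$.* Put $\Phi(a)=n^{-1}\sum C_jaC_j$. Polarization gives $\sum(u^tC_jv)^2\le1$ for unit vectors $u,v$. Therefore $\|\Phi(a)\|_\infty\le\|a\|_1/n$. It follows that $\Phi$ contracts all Schatten norms and that $\operatorname{Tr}\Phi^2\le n$.

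If $p$ is a polynomial with nonnegative coefficients and $p(0)=0$, then $p(\Phi)$ is cp and $\|p(\Phi)a\|_\infty\le p(1)\|a\|_1/n$. The singular value decomposition of $a$ now gives $\langle a,J_{p(\Phi)}a\rangle\le p(1)\|a\|_1^2/n$. Thus
$$p(\Phi)(I)\le p(1),\qquad J_{p(\Phi)}\le p(1),\qquad \operatorname{Tr}J_{p(\Phi)}\le np(1).\tag{1}$$

For symmetric $a$, the polarized hypothesis reads
$$\Phi(a)=-\tfrac12J_\Phi(a)+\tfrac1na+\tfrac1{2n}(\operatorname{tr}a)I.$$
So $\Phi_S$ has at most one eigenvalue above $1/n$. By assumption $\|J_\Phi\|_2^2\ge\eta n$, so by (1) at least $\eta n/2$ eigenvalues of $J_\Phi$ are $\ge\eta/2$. Hence at least $\eta n/3$ eigenvalues of $\Phi$ have absolute value at least $\rho_0=\eta/5$.

*Step 2: choice of parameters.* Fix an integer $K\ge4$, a number $\gamma>0$ and an integer $K'$ such that
$$4^K>400^2\rho_0^{-24},\qquad(1+\gamma)^{2K+4}\le2,\qquad 2e^{-K'}\rho_0^{-4K}\le4^{-K}.$$
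Let $\rho(b)$ be the $\lceil ne^{-b}\rceil$-th largest absolute value of an eigenvalue of $\Phi$. For $b\ge\sqrt{\log n}$ this is a nondecreasing function with values in $[\rho_0,1]$. So there is an integer $b$ between $\sqrt{\log n}$ and $C(\eta)\sqrt{\log n}$ with
$$\rho:=\rho(K'b)\le(1+\gamma)\rho(b).$$
Put
$$p_q(x)=x^2\Big(\frac{\rho+x}{2\rho}\Big)^{2q},\qquad\Psi=p_b(\Phi),\qquad\Xi=\Psi^2,\qquad\Theta=p_{Kb}(\Phi),\qquad D=\rho_0^{-2b}.$$
These three operators are cp and positive semidefinite. By (1), $\Psi$ satisfies the assumptions of Lemma 1.3.

*Step 3: the upper bound.* Take an orthonormal eigenbasis of $\Phi$ consisting of symmetric and skew matrices. Call a member $E$, with eigenvalue $\lambda$, *exceptional* if $|\lambda|>\rho$, or if $E$ is symmetric and $\lambda>1/n$. There are at most $2ne^{-K'b}$ of these. Each satisfies $\lambda^2\|E\|_\infty^2\le1/n$.

The quotient $p_q(\lambda)/\lambda^2$ is always at most $\rho_0^{-2q}$. It is at most $1$ for nonexceptional members, and at most $2\cdot4^{-q}$ for nonexceptional symmetric ones when $q\le Kb$. So Lemma 1.2 applies with $\varepsilon=2\cdot4^{-Kb}$:
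$$h_{2m}^{1/m}\le16m\,4^{-Kb}.\tag{2}$$
The same bounds give $\|\Theta\|_2^2\le2n$ and $\|\Xi_S\|_2\le8^{-b}\sqrt n$.

*Step 4: the lower bound.* All $\operatorname{Tr}\Phi^k$ are nonnegative, so discarding the odd powers of $\Phi$ decreases $\operatorname{Tr}\Theta\Xi$. Hence
$$\delta:=\frac1n\operatorname{Tr}\Theta\Xi\ge\frac1{2n}\sum_\lambda\lambda^6\Big(\frac{\rho+|\lambda|}{2\rho}\Big)^{(2K+4)b}\ge\tfrac12\rho_0^6e^{-b}2^{-b}\ge6^{-b}.$$

The products $w=B_lB_j$ define $\Xi$, and $\sum_ww(e,a)w(b',f)=\Xi(e_ae_f^t)(e,b')$. Symmetrizing in $a$ and $f$ shows that
$$\mathcal D(T)=-J_\Xi(T^t)+\mathcal E(T),\qquad\|\mathcal E\|_2=2\|\Xi_S\|_2.$$
Let $\Pi$ be the spectral projection of $J_\Xi$ for the eigenvalues $\ge\tau:=64^{-b}D^{-2}$. By (1), $\|J_\Xi(1-\Pi)\|_2\le8^{-b}\sqrt n$. Also $\operatorname{Tr}J_\Theta J_\Xi=\delta n$ and $\|J_\Theta\|_2^2\le2n$. Therefore
$$\sum_z\langle\mathcal D(T_z),\Pi T_z^t\rangle=-\delta n+O(8^{-b}n),\qquad\sum_z\|\Pi T_z^t\|_2^2=\operatorname{Tr}J_\Theta\Pi\le\delta n/\tau.$$
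By Cauchy–Schwarz, $\sigma\ge\delta\tau n/4\ge400^{-b}D^{-2}n$. Lemma 1.3 gives
$$h_{2m}^{1/m}\ge n^{-3/m}(400^2\rho_0^{-24})^{-b}.$$
For $m=\lceil\log n\rceil$ and large $n$ this contradicts (2). ∎

## 2. Heights of mappings

In this section we attach arithmetic divisor classes to the maps and compute their intersections.

Fix $Y$ as in Theorem 0.3, of genus $h$, with Jacobian $J$. Let $A\subset J$ have dimension $a\ge2$ and property (R), and let $e\in\operatorname{End}(J)\otimes\mathbb Q$ be the orthogonal projector onto $A$. By (R), all primitive idempotents of $\operatorname{End}(A)\otimes\mathbb R$ have rank one on the tangent space. The Rosati involution $\dagger$ is positive, so $e=e_1+\dots+e_a$ with orthogonal symmetric idempotents $e_i$ of rank one. Embed $Y$ by $\iota(y)=y-\xi$, where $(2h-2)\xi=K_Y$.

By a *class* we mean a real combination of integrable adelic line bundles on a projective variety over a number field [Zha]. Intersection numbers are divided by the degree of the field. Let $\mathsf F_0$ be the pull-back of a class of degree one on the base. We use the projection formula, the nonnegativity of products of nef classes, and the following known facts.

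a) *Hodge index theorem* ([Fal], [Hri], [YZ, Theorem 1.3]). A class $N$ of degree zero on a curve has $N^2\le0$.

b) Suppose that $M$ has a section with divisor $Z$ and of norm $\le1$ at all places. Then $M\cdot N_1\cdots N_k\ge N_1\cdots N_k\cdot Z$ for nef classes $N_i$ (see [CT]). Any nonzero section has this property after we rescale the metrics by constants, which adds a multiple of $\mathsf F_0$ to $M$.

c) The class $\theta$ of twice a symmetric theta divisor on $J$, with its canonical metrics, is nef [Zha]. Its height function is the Néron–Tate height $\hat h$. For maps to $J$ we have $\varphi^*\theta=P(\varphi,\varphi)$, where $P$ is symmetric and bilinear, and $P(\alpha\varphi,\psi)=P(\varphi,\alpha^\dagger\psi)$. We extend $P$ to real combinations of maps. Inequalities extend by continuity.

d) For any curve $C$, the Deligne self-pairing of the canonically metrized Poincaré bundle along $J(C)\times C\to J(C)$ is $-\theta_{J(C)}$ ([MB], [Yua, §2]). At a point of $J(C)$ this is the Faltings–Hriljac formula.

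**The set-up.** Let $X$ have genus $g$, and let $\Omega$ be a set of maps $X\to Y$ of one degree $d\le g$. Suppose that everything, including $\operatorname{End}(J)$, is defined over a number field $k$. Put $V=\operatorname{Mor}_k(X,A)\otimes\mathbb R$, and let $\Gamma=A(k)\otimes\mathbb R$ be the subspace of constants. Then $n:=\dim V/\Gamma\le2ag$. We also write $f$ for the element $e\iota f$ of $V$, and $\varphi_f$ for its image in $V/\Gamma$.

Put $d_0=2ad$. **From now on, intersection numbers on $X$ are multiplied by $d_0$.** Set
$$B=P/d_0,\qquad B(\varphi)=B(\varphi,\varphi),\qquad\mathsf F=\mathsf F_0/d_0,\qquad L_f=B(f),\qquad|\varphi|_0^2=\deg B(\varphi).$$
Then $|\cdot|_0$ is a Euclidean norm on $V/\Gamma$, and $|\varphi_f|_0=1$. We have $\mathsf F\cdot N=\deg N$, and $B(\gamma)=\hat h(\gamma)\mathsf F$ for $\gamma\in\Gamma$. The number $\kappa=L_f^2\ge0$ depends only on $Y$ and $A$. Fact d) for $Y$ gives
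$$B(f,\gamma)^2=-\hat h(\gamma)/2a\qquad(\gamma\in\Gamma).\tag{3}$$
On classes of degree zero, $\|N\|=\sqrt{-N^2}$ is a Hilbert seminorm. For nef classes of equal degree,
$$0\le\|N-N'\|^2=2N\cdot N'-N^2-N'^2\le2N\cdot N'.\tag{4}$$

**Assume that Theorem 0.3 is false.** Then there are $\eta>0$ and a sequence of such pairs $(X,\Omega)$, with $g\to\infty$, satisfying
$$\#\Omega=\lceil e^{\eta g}\rceil,\qquad|\varphi_f-\varphi_{f'}|_0\ge c\ \ (f\ne f'),\qquad d\ge cg,\qquad n\ge cg.\tag{5}$$

Indeed, a complex curve with finitely many maps to $Y$ can be specialized to $\overline{\mathbb Q}$, keeping the genus and keeping the maps distinct and nonconstant. Fixing $d$ costs a factor $g$.

Since $a\ge2$, the pull-back of $\theta$ under $(y,y')\mapsto e\iota(y)-e\iota(y')$ is a big $\mathbb Q$-divisor on $Y\times Y$. Write it as an ample divisor plus an effective one, $Z$. The second condition in (5) holds unless $(f,f')$ maps $X$ into $Z$. For given $f$ this excludes boundedly many $f'$, so we may pass to a subset of positive density.

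Packing now gives $n\ge cg$. Only $s=O(d)$ distances occur between the $\varphi_f$, so $\#\Omega\le\binom{n+s}{s}$ by [DGS]. This forces $d\ge cg$.

All symbols $O$ and $o$ below refer to this sequence. Constants depend only on $Y$, $A$ and $\eta$, unless we say otherwise.

**Lemma 2.1.** *$B(\varphi)=\sum_iB(e_i\varphi)$, and $B(e_i\varphi)^2=0$ for all $\varphi\in V$.*

*Proof.* The first assertion follows from c). A curve $Z\subset A$ is a component of a complete intersection of $a-1$ sections of some multiple $m\theta$. For $\alpha\in\operatorname{End}(A)$, repeated use of b) gives, with a constant $t$ depending on $Z$,
$$0\le(\alpha^*\theta)^2\cdot Z\le(\alpha^*\theta)^2(m\theta+t\mathsf F_0)^{a-1}.$$
Pulling back by $[2]$ shows that $(\alpha^*\theta)^2\theta^{a-1}=0$. So the right side is a fixed multiple of the geometric intersection number $(\alpha^*\theta)^2\theta^{a-2}$.

The inequality extends to real $\alpha$. For $\alpha=e_i$ that number vanishes, because $e_i$ has rank one. Taking for $Z$ the image of $X$, we get $B(e_i\varphi)^2=0$ for every morphism $\varphi$. This polynomial identity extends to $V$. ∎

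**Lemma 2.2.** *If the $\gamma_j\in\Gamma$ are orthonormal for $\hat h$, then $\|\sum B(\varphi_j,\gamma_j)\|^2\le C\sum|\varphi_j|_0^2$.*

*Proof.* Let $\varphi^*:J\to J(X)$ be dual to the homomorphism induced by $\varphi$. By d) for $X$, the left side equals $d_0^{-1}\sum_{j,l}\langle\varphi_l\varphi_j^*\gamma_j,\gamma_l\rangle$, where the brackets denote the Néron–Tate pairing.

Expand $\psi\varphi^*/d_0$ in a fixed basis of $\operatorname{End}(J)\otimes\mathbb R$. The coefficients have the form $\deg B(\alpha\psi,\varphi)$, so they are $O(|\psi|_0|\varphi|_0)$. Our quadratic form on $(V/\Gamma)\otimes\Gamma$ is thus a sum of boundedly many tensor products of bounded bilinear forms. ∎

**Lemma 2.3.** *Let $f\in\Omega$, $\psi\in V$ and $H\ge1$, with $|\psi|_0=O(1)$ and $L_f\cdot B(\psi)=O(H)$. Then*
$$B(f,\psi)^2=-\frac1{2a}L_f\cdot B(\psi)+O(\sqrt H).$$

*Proof.* Put $u=\iota f$. Then $B(u,\psi)=B(f,\psi)$. The class $E=B(u)-\frac haL_f$ comes from a fixed class of degree zero on $Y$, so $\|E\|$ and $E\cdot L_f$ are $O(1)$. By (4) and Cauchy–Schwarz, $E\cdot B(\psi)=O(\sqrt H)$ and $B(\psi)^2=O(H)$. So it suffices to prove that, in the *unscaled* intersection product,
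$$P(u,\psi)^2=-\frac1{2h}P(u,u)\cdot P(\psi,\psi)+O(d\sqrt H).\tag{6}$$

On $X\times Y$ regard $u,\psi$ as functions of the first variable and $\iota$ as a function of the second. Put
$$b=P(u,u)+P(\psi,\psi),\qquad\ell=P(\iota,\iota),\qquad p=P(\psi,\iota).$$
For $t>0$ the projection formula gives $(b+t^2\ell)^3=O(t^2dH+t^4d)$. The value of $P$ on any two of $u,\psi,t\iota$ is a difference of nef classes dominated by $C(b+t^2\ell)$. So a triple product of values of $P$, in which $\iota$ occurs $j$ times, is $O(t^{2-j}dH+t^{4-j}d)$. Letting $t\to0$, we see that it vanishes for $j\le1$. Taking $t^2=H$, we see that it is $O(d\sqrt H)$ for $j\ge3$.

The usual formula for the diagonal of $Y\times Y$ shows that
$$G=\frac1{2h}\big(P(u,u)+\ell\big)-P(u,\iota)+C\mathsf F_0$$
has a section of norm $\le1$ whose divisor is the graph of $f$. Here $C$ depends only on $Y$. By b), the bilinear form
$$\delta(N,N')=G\cdot N\cdot N'-(N\cdot N')|_{\text{graph}}$$
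is nonnegative on nef classes.

Up to $O(d\sqrt H)$, both terms of $\delta(b+\ell,b+\ell)$ equal $b^2+2b\cdot P(u,u)$, computed on $X$. Since $b+\ell\pm2p$ are nef, it follows that $\delta(p,p)=O(d\sqrt H)$. The restriction of $p$ to the graph is $P(u,\psi)$. Finally, by d),
$$G\cdot p^2=\frac1{2h}P(u,u)\cdot p^2+O(d\sqrt H)=-\frac1{2h}P(u,u)\cdot P(\psi,\psi)+O(d\sqrt H).$$
This proves (6). ∎

**Lemma 2.4.** *Let $f\in\Omega$ and $\chi\in V$, with $\nu:=|\chi|_0^2=\langle\chi,f\rangle_0\in[\frac34,1]$. Then $L_f\cdot B(\chi)\le C(1+B(\chi)^2)$.*

*Proof.* Put $N=B(\chi)$, $t=L_f\cdot N$ and $s=N^2$. The pairing of $B(\cdot,\cdot)$ with a nef class is positive semidefinite. Therefore $|B(f,\chi)\cdot L_f|\le\sqrt{\kappa t}$ and $|B(f,\chi)\cdot N|\le\sqrt{st}$.

The class $B(f,\chi)-\frac\nu2L_f-\frac12N$ has degree zero. By Lemma 2.3 its square is
$$\Big(\frac\nu2-\frac1{2a}\Big)t+O(1+s+\sqrt t+\sqrt{st}).$$
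This is $\le0$, while the coefficient of $t$ is at least $1/8$. ∎

## 3. Two lemmas on probability distributions

For a probability measure $\mu$ on $\Omega$, let $m(\mu)$ and $\Sigma(\mu)$ be the mean and the covariance of $\varphi_f$ in $(V/\Gamma,|\cdot|_0)$.

**Lemma 3.1.** *There are measures $\mu$ on $\Omega$ with $\operatorname{tr}\Sigma(\mu)\ge c$ and the following property. If $\operatorname{KL}(\mu'|\mu)=o(g)$, then*
$$|m(\mu')-m(\mu)|_0+\|\Sigma(\mu')-\Sigma(\mu)\|_1=o(1).$$

*Proof.* Put $Q(\mu)=I+n\Sigma(\mu)$ and $G(\mu)=n|m(\mu)|_0^2-\log\det Q(\mu)$. Then $|G|\le n$. Let $\mu$ maximize $\operatorname{Ent}+\lambda G$, where $\lambda=\eta g/4n$. Its entropy is at least $\eta g/2$. So no atom has mass above $2/3$ for large $g$, and (5) gives $\operatorname{tr}\Sigma(\mu)\ge c$.

The maximum is interior, since the entropy has infinite slope at the boundary. Stationarity and maximality give, for every $\mu'$,
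$$\operatorname{KL}(\mu'|\mu)\ge\lambda\big(G(\mu')-G(\mu)-dG_\mu(\mu'-\mu)\big).$$
Put $v=m(\mu')-m(\mu)$, $Q=Q(\mu)$ and $S=Q^{-1/2}Q(\mu')Q^{-1/2}$. The bracket equals
$$n|v|_0^2+n\langle v,Q^{-1}v\rangle_0+\operatorname{tr}(S-I-\log S),$$
and all three terms are nonnegative.

Let $u$ be a unit eigenvector of $\Sigma(\mu)$ with eigenvalue $s$, and take $\mu'=(1+t\langle u,\varphi_f-m(\mu)\rangle_0)\mu$ with small $t$. We get $t^2s\ge\lambda nt^2s^2$. Thus $Q\le1+1/\lambda=O(1)$.

If now $\operatorname{KL}(\mu'|\mu)=o(g)$, then $v=o(1)$ and $\|S-I\|_1=o(n)$. The lemma follows. ∎

The next lemma says that, after a cheap conditioning, Gaussian integration by parts holds approximately for a given polynomial.

**Lemma 3.2.** *Let $\varphi$ be a random vector with finitely many values in a Euclidean unit ball. Let $F$ be a polynomial and $T>0$, and put*
$$\epsilon=\mathbb E\sum_{j\ge3}T^{1-j}\|\nabla^jF(\varphi)\|_2^2.$$
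*There is a random variable $y$, whose mutual information with $\varphi$ is at most $3T/2$, such that the conditional mean $m$ and covariance $\Sigma$ of $\varphi$ given $y$ satisfy*
$$\mathbb E\|\Sigma\|_2^2\le1/T,\qquad\big|\mathbb E\langle\nabla F(\varphi),\varphi-m\rangle-\mathbb E\langle\nabla^2F(\varphi),\Sigma\rangle\big|\le3\sqrt\epsilon.$$

*Proof.* Let $y$ consist of $y_i=\varphi+W_i/\sqrt T$ for $i=1,2$ and of $t\varphi+\sqrt tW_3$, where the $W_i$ are independent standard Gaussian vectors. For $t\le T$ the information bound is the capacity bound for a Gaussian channel. We have the standard identity $\frac d{dt}\mathbb E\operatorname{tr}\Sigma=-\mathbb E\|\Sigma\|_2^2$ (see [EM]). So some $t\le T$ gives $\mathbb E\|\Sigma\|_2^2\le1/T$.

Let $\tilde F=e^{-\Delta/2T}F$, where $\Delta$ is the Laplacian. The Hermite expansion of $\tilde F(\varphi+W/\sqrt T)$ is
$$\sum_j\frac{T^{-j/2}}{j!}\langle\nabla^jF(\varphi),\mathrm{He}_j(W)\rangle,$$
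and likewise for derivatives. Put $M=\nabla^2\tilde F(y_1)$ and $v=\nabla\tilde F(y_2)-My_2$. Then $\mathbb E\|M-\nabla^2F(\varphi)\|_2^2\le T\epsilon$. Moreover
$$v-\big(\nabla F(\varphi)-M\varphi\big)=\big(\nabla^2F(\varphi)-M\big)W_2/\sqrt T+(\text{Hermite terms of degree}\ge2\text{ in }W_2)$$
has mean square at most $2\epsilon$.

Since $v$ and $M$ are functions of $y$, we have $\mathbb E\langle v,\varphi-m\rangle=0$ and $\mathbb E\langle M\varphi,\varphi-m\rangle=\mathbb E\langle M,\Sigma\rangle$. By Cauchy–Schwarz the difference in the lemma is at most $\sqrt{2\epsilon}+\sqrt\epsilon$. ∎

## 4. Sets of mappings of given diameter

For $f_0\in\Omega$ and $H\ge1$ consider the ball
$$\Omega(f_0,H)=\{f\in\Omega:\|L_f-L_{f_0}\|^2\le H\}.$$
We study it first for bounded $H$, and then for $H\to\infty$.

Put $L=L_{f_0}+H\mathsf F$, so that $L^2=\kappa+2H$. Give $V$ the Euclidean norm
$$|\varphi|^2=B(\varphi)\cdot L/L^2.$$
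Then $|\varphi|_0\le C|\varphi|$, and $|f|\le1$ on the ball. On $\Gamma$ we have $|\gamma|^2=\hat h(\gamma)/L^2$. We identify $V/\Gamma$ with the orthogonal complement $V_0$ of $\Gamma$.

**Proposition 4.1.** *If $H=O(1)$, then $\#\Omega(f_0,H)\le e^{o(g)}$.*

*Proof.* Constants may depend on the bound for $H$.

*Step 1: an $L^4$ estimate.* Let $\nu$ be the hyperbolic area on the disjoint union of the complex conjugates $X^\sigma$, scaled to total mass one. Write $w_\varphi\nu$ for the curvature of $B(\varphi)$, averaged over $\sigma$. Since $cg\le d\le g$, the function $w_\varphi$ is comparable to $\sum_i|\varphi^*\omega_i|^2$. Here the $\omega_i$ form an orthonormal basis of holomorphic forms on $A^\sigma$, and norms are hyperbolic. The curve $Y$ has finitely many conjugates, so the Schwarz lemma gives $w_f\le C$ for all $f\in\Omega$.

A smooth conjugation-invariant function $u$ defines a class of degree zero, the trivial bundle with metric $e^{-u}$. Its square is $-c\,d_0g\int|\nabla u|^2d\nu$. Its product with $B(\varphi)$ is $d_0\int uw_\varphi\,d\nu$. By (4), $\|B(\varphi)-|\varphi|_0^2L_{f_0}\|\le C|\varphi|^2$. So Cauchy–Schwarz gives
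$$\int uw_\varphi\,d\nu\le C\big(\|u\|_{L^2}+\|\nabla u\|_{L^2}\big)|\varphi|^2.$$

Let $\mathcal K$ be convolution with a fixed radial bump function on the hyperbolic plane. It is self-adjoint, and $\mathcal K$ and $\nabla\mathcal K$ are bounded on $L^2$, uniformly in $X$. The mean value inequality for holomorphic forms gives $w_\varphi\le C\mathcal Kw_\varphi$. Taking $u=\mathcal K^2w_\varphi$, we obtain $\|w_\varphi\|_{L^2}\le C|\varphi|^2$.

Choose a point according to $\nu$, and choose a unit tangent vector $v$ there and an index $i$ uniformly. Define a random vector $\ell\in V_0$ by $\langle\ell,\varphi\rangle=\operatorname{Re}\varphi^*\omega_i(v)$. We have shown that
$$c|\varphi|_0^2\le\mathbb E\langle\ell,\varphi\rangle^2\le C|\varphi|^2,\qquad\mathbb E\langle\ell,\varphi\rangle^4\le C|\varphi|^4,\qquad|\langle\ell,\varphi_f\rangle|\le C.\tag{7}$$

*Step 2: a Gaussian width.* Put $S=\mathbb E\,\ell\ell^t$. By (5) and (7), the vectors $S\varphi_f$, for $f$ in the ball, are $c$-separated. Let $W$ be a standard Gaussian vector in $V_0$. Sudakov's inequality [LT, Theorem 3.18] gives
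$$c\sqrt{\log\#\Omega(f_0,H)}\le\mathbb E_W\max_f\langle SW,\varphi_f\rangle,\qquad SW=\mathbb E_\ell\,|\ell|\,t_\ell\,\ell,$$
where $t_\ell=\langle\ell,W\rangle/|\ell|$.

Fix $R>1$. By (7), the $\ell$ with $|\ell|<\sqrt n/R$ contribute $O(\sqrt n/R)$, and we discard them. Split $t=u_1(t)+u_2(t)$, where $u_1$ is the multiple of $t\,1_{|t|>R}$ for which $u_2$ is orthogonal to $t$ in Gaussian measure. Then $\mathbb E|u_1|\le1/R$, so $u_1$ contributes $O(\sqrt n/R)$.

The function $u_2$ is odd, so its Hermite expansion starts in degree three. With an independent copy $\ell'$ of $\ell$ we get
$$\mathbb E_W\big|\mathbb E_\ell\,|\ell|u_2(t_\ell)\ell\big|^2\le C(R)\,\mathbb E\frac{\langle\ell,\ell'\rangle^4}{|\ell|^2|\ell'|^2}\le C(R)\,\frac{R^2}n\,\mathbb E|\ell|^2\le C(R).$$
Thus $\sqrt{\log\#\Omega(f_0,H)}\le C\sqrt n/R+C(R)$ for every $R$. ∎

**Proposition 4.2.** *Let $\mu$ be as in Lemma 3.1. Suppose that $H\to\infty$ and $\mu(\Omega(f_0,H))\ge\frac12$. Then there are $f_1\in\Omega$ and $\mu'$ with $\operatorname{KL}(\mu'|\mu)=o(g)$ and $\mathbb E_{f\sim\mu'}L_f\cdot L_{f_1}=o(H)$.*

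Two lemmas prepare the use of Lemma 3.2. Consider polynomial maps $u$ of bounded degree from $V_0$ to Euclidean spaces. Call $u$ *tame* if, uniformly on the unit ball,
$$\|\nabla^ju\|_2^2=O(g^j)\ \ (j\ge0),\qquad\|\nabla u\|_\infty=O(1),\qquad\|\nabla^2u\|_\infty^2=O(g),$$
$$\|\nabla^2u\|_4^4=o(g^3),\qquad\|\nabla^ju\|_\infty^2=o(g^{j-1})\ \ (j\ge3).$$
Then $\|\nabla^ju\|_4^2$ is $O(g^{1/2})$ for $j=1$, and $o(g^{j-1/2})$ for $j\ge2$. For scalar $u$ all Schatten norms of $\nabla^ju$ coincide.

**Lemma 4.3.** *Tameness is preserved by sums and by linear maps of bounded norm. If $u,v$ are tame, so are $\langle u,v\rangle$ and $\varphi\otimes u(\varphi)$. If $u$ is tame with values in $V_0\otimes E$, so is its contraction with $\varphi$.*

*Proof.* The first assertion is clear. For the others we use the Leibniz rule.

A term of $\nabla^{i+j}\langle u,v\rangle$ has norm at most $\|\nabla^iu\|_4\|\nabla^jv\|_4$. If $i=0$, its norm is at most $|u|\,\|\nabla^jv\|_\infty$. These bounds suffice.

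For $\varphi\otimes u$, the new terms of the $j$-th derivative are $\mathrm{id}\otimes\nabla^{j-1}u$. Their $p$-norm is $n^{1/p}\|\nabla^{j-1}u\|_p$, which again suffices.

For the contraction, the new terms are $\nabla^{j-1}u$ with the factor $V_0$ moved from the target to the source. Their squared Hilbert–Schmidt norm is $O(g^{j-1})$, which settles $j\le2$. Pairing with a unit vector of $E$ projects $\nabla^{j-1}u$ to a subspace of dimension $n$. So for $j\ge3$ the squared operator norm is at most $\sqrt n\|\nabla^{j-1}u\|_4^2=o(g^{j-1})$. ∎

Write a class as $N=tL+N'$ with $N'\cdot L=0$, and put $\|N\|_L^2=t^2-N'^2/L^2$. By the Hodge index theorem, the span of $B(V,V)$ and $\mathsf F$, modulo null vectors, becomes a Euclidean space $\mathcal N$. On it the bilinear form $N_1\cdot N_2/L^2$ has norm one, and $\|L^2\mathsf F\|_L=\sqrt2$.

Since $B(\varphi)^2\ge0$, we have $\|B(\varphi,\psi)\|_L\le C|\varphi||\psi|$ on $V$. The classes $B(V_0,\Gamma)$ are orthogonal to $L$. So by Lemma 2.2, $B$ induces a linear map $V_0\otimes\Gamma\to\mathcal N$ of bounded norm.

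**Lemma 4.4.** *The map $B:V_0\to\mathcal N$ is tame.*

*Proof.* The bound $\|B(\varphi,\psi)\|_L\le C|\varphi||\psi|$ gives every condition except the one on the $4$-norm.

Write $B(e_i\varphi)=\beta_i(\varphi)L+N_i(\varphi)$ with $N_i\cdot L=0$. By Lemma 2.1,
$$0\le\beta_i(\varphi)\le|\varphi|^2,\qquad\|N_i(\varphi)\|_L=\beta_i(\varphi).$$
So $N_i$ is the composite of the contraction $\beta_i^{1/2}$ with a quadratic map between unit spheres. Theorem 1.1 gives $\|\nabla^2N_i\|_4^4=o(g^3)$. Finally $\|\nabla^2\beta_i\|_4^4=O(g^2)$. ∎

*Proof of Proposition 4.2.* Throughout, $f$ lies in the ball.

*Step 1: removing the constants.* The quartic form $Q(\varphi)=B(\varphi)^2/L^2$ on $V$ is nonnegative, its polarization is bounded, and $Q(f)=\kappa/L^2=o(1)$. Define a cubic map $z:V_0\to\Gamma$ by
$$\langle z(\varphi),\gamma\rangle=B(\varphi)\cdot B(\varphi,\gamma)/L^2.$$
By (3),
$$Q(\varphi_f+\gamma)=Q(\varphi_f)+4\langle z(\varphi_f),\gamma\rangle+(2-2/a)|\gamma|^2.$$
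Put $s(\varphi)=\varphi-\frac a{a-1}z(\varphi)$ and $F=Q\circ s$. Then $s(\varphi_f)$ minimizes $Q$ on $f+\Gamma$. Hence $F(\varphi_f)=o(1)$ and $|s(\varphi_f)-f|=o(1)$.

The map $z$ is obtained from $B$ by a bounded linear map $\mathcal N\to V_0\otimes\Gamma$, followed by contraction with $\varphi$. So Lemmas 4.3 and 4.4 show in turn that $z$, $B\circ s$ and $F$ are tame. In particular $\|\nabla^jF\|_2^2=o(g^{j-1})$ for $j\ge3$.

*Step 2: the Hessian.* Since $Q\ge0$ has bounded Hessian near $f$, its gradient at $s(\varphi_f)$ is $o(1)$. Therefore $\nabla F(\varphi_f)=o(1)$. For $\psi\in V_0$ put $\psi'=\nabla s(\varphi_f)\psi$. The chain rule and Lemma 2.3 give
$$\nabla^2F(\varphi_f)(\psi,\psi)=\frac{4L_f\cdot B(\psi')+8B(f,\psi')^2}{L^2}+o(|\psi|^2)=\Big(4-\frac4a\Big)\frac{L_f\cdot B(\psi')}{L^2}+o(|\psi|^2).$$
Define a positive semidefinite form on $V/\Gamma$ by
$$q_f(\psi)=\min_{\gamma\in\Gamma}L_f\cdot B(\psi+\gamma).$$
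As $a\ge2$, the Hessian is at least $2q_f(\psi)/L^2-o(|\psi|^2)$.

*Step 3: conditioning.* Draw $f$ from $\mu$ conditioned on the ball. Apply Lemma 3.2 to $\varphi_f$ and $F$, with $T/g$ tending to zero so slowly that $\epsilon\to0$ and $T\to\infty$. We obtain $\mathbb E\langle q_f,\Sigma\rangle=o(H)$.

By Markov's inequality, some value of $y$ gives a conditional law $\mu'$ with
$$\operatorname{KL}(\mu'|\mu)=o(g),\qquad\|\Sigma\|_\infty=o(1),\qquad\mathbb E_{f\sim\mu'}\langle q_f,\Sigma\rangle=o(H).\tag{8}$$

*Step 4: the classes $L_f$ cluster.* For a class $N$ and $\psi\in V_0$, define $\psi(N)\in\Gamma$ as the vector whose Néron–Tate product with each $\gamma$ is $B(\psi,\gamma)\cdot N$. Completing the square gives
$$L_f\cdot B(\psi+\gamma)=q_f(\psi)+\hat h(\gamma+\psi(L_f)).$$
Let $E=L_f-L_{f'}$. Using (4), compare both $|\psi|_0^2L_f$ and $|\psi|_0^2L_{f'}$ with the nef class $B(\psi-\psi(L_f))$. This yields
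$$|\psi|_0^2\,\|E\|^2\le4\big(q_f(\psi)+q_{f'}(\psi)+\hat h(\psi(E))\big).$$

Pair this inequality of quadratic forms in $\psi$ with $\Sigma$. By Lemma 3.1 the left side becomes at least $c\|E\|^2$. By Lemma 2.2 and duality, the form $\psi\mapsto\hat h(\psi(E))$ has trace $O(\|E\|^2)$. So by (8) it contributes $o(\|E\|^2)$.

Averaging over $f,f'\sim\mu'$, we get $\mathbb E\|L_f-L_{f'}\|^2=o(H)$. Since $L_f\cdot L_{f'}=\kappa+\frac12\|L_f-L_{f'}\|^2$, a suitable $f_1$ exists. ∎

## 5. The number of mappings

*Proof of Theorem 0.3.* Take the sequence (5) and the measures $\mu$ of Lemma 3.1. Let $H\ge1$ be the smallest number for which some ball $\Omega(f_0,H)$ has mass at least $\frac12$.

Suppose that $H$ is bounded along a subsequence. By Proposition 4.1, $\mu$ then has an atom of mass $e^{-o(g)}$. The point mass at this atom has covariance zero, which contradicts Lemma 3.1. Hence $H\to\infty$.

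Take $\mu'$ and $f_1$ from Proposition 4.2. Then $\mathbb E_{\mu'}q_{f_1}(\varphi_f)=o(H)$. Choose $H'=o(H)$ with $H'\to\infty$ such that this expectation is $o(H')$. In $(V/\Gamma,|\cdot|_0)$ let $\Pi$ be the spectral projection of $q_{f_1}$ for the eigenvalues above $H'$. Then $\mathbb E_{\mu'}|\Pi\varphi_f|_0^2=o(1)$. By Lemma 3.1 the same holds for $\mu$.

So the $f$ with $|\Pi\varphi_f|_0^2\le\frac14$ have $\mu$-mass at least $\frac12$. For such an $f$, lift $(1-\Pi)\varphi_f$ to $\chi\in V$ with $L_{f_1}\cdot B(\chi)\le H'$. By (4), $B(\chi)^2\le2H'$. Lemma 2.4 gives $L_f\cdot B(\chi)=O(H')$.

By (4) again, both $L_f$ and $L_{f_1}$ lie within $O(\sqrt{H'})$ of $B(\chi)/|\chi|_0^2$. Thus $\Omega(f_1,CH')$ has mass at least $\frac12$. This contradicts the minimality of $H$. ∎

**Corollary 5.1.** *The bound $\#R(X,Y)\le e^{o(g)}$ holds if $Y$ has genus at least two and is one of the following:*

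1. *a modular curve, for any congruence subgroup of $SL_2(\mathbb Z)$;*
2. *a Shimura curve $X_0^D(N)$;*
3. *a curve whose Jacobian has complex multiplication, for example a Fermat curve;*
4. *a curve of genus two over $\overline{\mathbb Q}$ whose Jacobian has Picard number at least two.*

*Proof.* Property (R) says that all primitive idempotents have rank one. So it passes to products and to isogeny factors.

In cases 1 and 2 the Jacobian is an isogeny factor of a product of abelian varieties attached to newforms of weight two ([Shi], [Rib]). The Hecke field of such a variety has degree equal to its dimension, and is totally real or CM. In the first case (R) is clear. In the second, the Atkin–Lehner involution acts on the field by conjugation. Together with each factor $\mathbb C$ of the field tensored with $\mathbb R$, it generates $M_2(\mathbb R)$, and (R) follows.

In case 3 use the maximal totally real subalgebra of the CM algebra. In case 4 use the two spectral projections of a nonscalar symmetric endomorphism. ∎

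We return to the setting of [BD].

**Theorem 5.2.** *Let $Y$ be a projective variety with a rational map, generically finite onto its image, to a product of curves satisfying the hypothesis of Theorem 0.3. For each $n$ and $\varepsilon>0$, every smooth projective $n$-fold $X$ with ample canonical bundle satisfies*
$$\#R(X,Y)\le C(Y,n,\varepsilon)\,e^{\varepsilon K_X^n}.$$

*Proof.* Discard the factors $Y_i$ that $Y$ does not dominate. If $\delta$ is the degree of $Y$ over its image, then $\#R(X,Y)\le\delta\prod\#R(X,Y_i)$.

The bundle $sK_X$ is very ample for some $s=s(n)$ [Dem]. A general curve cut out by $n-1$ members of $|sK_X|$ has genus $O_n(K_X^n)$. The finitely many elements of $R(X,Y_i)$ restrict to distinct nonconstant maps on it. Now apply Theorem 0.3. ∎

**Remark 5.3.** We have not made the term $o(g)$ explicit. Property (R) enters only through Lemma 2.1, which is used for the $4$-norm estimate in Lemma 4.4. That estimate for $A=J$ would extend Theorem 0.3 to every curve of genus at least two over $\overline{\mathbb Q}$. We do not know whether it holds.
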